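\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\E}{\mathsf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{\textbf{Deducing a bound in the three-letter Density Hales-Jewett Theorem from a sparse counting lemma}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parskip 7pt
\parindent 0pt

\begin{abstract}
We prove the following quantitative form of the Density Hales-Jewett Theorem on three letters.
\begin{thm*}
There is an absolute constant $C$ such that, if $0<\delta\le 1/2$ and
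\[N\ge \exp\big(\exp\big(C(\log(1/\delta))^{13}\big)\big),\]
then every $A\subseteq[3]^N$ with $|A|\ge\delta 3^N$ contains a combinatorial line.
\end{thm*}
Thus a line-free set has density at most $\exp(-c(\log\log N)^{1/13})$ for large $N$. The best earlier bound, due to Bhangale, Khot, Liu and Minzer, was $O((\log\log\log\log N)^{-c})$. We reduce the theorem to a statement about certain extremal configurations, and then find a line in such a configuration as a triangle in a sparse tripartite graph. The main new tool is an almost periodicity theorem for convolutions of functions of Poisson random sets.
\end{abstract}

\tableofcontents

\section{Introduction}

A \textbf{combinatorial line} in $[k]^N$ is obtained by fixing the letters outside a nonempty set $I\subseteq[N]$ and letting the coordinates in $I$ take a common value, which runs through $[k]$. This paper concerns the bounds in the following result of Furstenberg and Katznelson~\cite{FK}.

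\begin{thm}[Density Hales-Jewett Theorem]\label{thm:DHJ}
Given $k\ge2$ and $\delta>0$, there is $N_0$ such that for $N\ge N_0$ every subset of $[k]^N$ of density at least $\delta$ contains a combinatorial line.
\end{thm}

The original proof is infinitary and gives no value for $N_0$, and the same is true of Austin's proof through a removal lemma~\cite{Aus}. The first bounds were found by Polymath~\cite{Pol12}, whose argument was simplified by Dodos, Kanellopoulos and Tyros~\cite{DKT}. They are of Ackermann type in general, and a tower of height $O(\delta^{-2})$ when $k=3$. A recent preprint of Shelah~\cite{She} announces a primitive recursive bound for all $k$, in the Grzegorczyk class $\mathcal{E}^5$.

The case $k=2$ follows from Sperner's Theorem. The case $k=3$ already contains Roth's Theorem and the Corners Theorem of Ajtai and Szemer\'edi~\cite{AS}. Here the best known bound is that of Bhangale, Khot, Liu and Minzer~\cite{BKLM}, who showed that $N_0$ may be taken to be four exponentials of a power of $1/\delta$. We replace this by two exponentials of a power of $\log(1/\delta)$.

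\begin{thm}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that for $k=3$ and $0<\delta\le1/2$, Theorem~\ref{thm:DHJ} holds with
\[N_0(\delta)=\exp\big(\exp\big(C(\log(1/\delta))^{13}\big)\big).\]
\end{thm}

The first part of the next corollary is the corresponding form of the statement about stochastic processes used in~\cite{FK,Aus}.

\begin{cor}\label{cor:main}
Let $0<\delta\le1/2$ and $N\ge N_0(\delta)$.
\begin{enumerate}
\item[(a)] If $(A_w)_{w\in[3]^N}$ are events of probability at least $\delta$, then the three events indexed by some line have an intersection of positive probability.
\item[(b)] Every colouring of $[3]^N$ with at most $1/\delta$ colours has a monochromatic line.
\item[(c)] If $p\ge3$ is prime, every subset of $\mathbb{F}_p^N$ of density at least $\delta$ contains a progression $x,x+d,x+2d$ with $d\in\{0,1\}^N\setminus\{0\}$.
\end{enumerate}
\end{cor}

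\textbf{Proof}\quad In (a), the set of those $w$ for which $A_w$ occurs has density at least $\delta$ with positive probability, and there are finitely many lines. For (b), take the largest colour class. For (c), apply (a) to the translates $A-w$ of the given set $A$. \qed

Part (b) bounds the Hales-Jewett number for three letters and $r\ge2$ colours by $\exp(\exp(C(\log r)^{13}))$. The earlier bounds were doubly exponential in $r$ itself: see Conlon~\cite{Con} and Mouhib~\cite{Mou}.

Theorem~\ref{thm:main} is probably not the final answer. The densest known line-free subsets of $[3]^N$ have density $\exp(-O(\sqrt{\log N}))$~\cite{Pol10}, so one hopes for an upper bound of the form $\exp(-(\log N)^c)$. We fall one logarithm short of this, and we prove nothing new for $k\ge4$.

The proof keeps the line-free set inside an intersection of three insensitive sets, one for each letter. We assign a score to such a configuration, and call it `sated' if its score cannot be appreciably increased in a much smaller dimension. The term is borrowed from~\cite{Aus}, where an infinitary maximality property plays a similar role. In a small random subcube, lines arise from triangles in a tripartite graph. In each of its three bipartite pieces, two of the insensitive sets restrict the vertices and the third restricts the edges. Most of our work goes into showing that satedness makes this third set pseudorandom, after a small part of it is removed. A counting lemma then supplies a triangle.

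Several ideas here come from earlier work. Insensitive sets and random restrictions are used as in~\cite{Pol12}. Working relative to a pseudorandom container is Shkredov's strategy for corners~\cite{Shk}, and was brought to the present problem in~\cite{BKLM}. The use of three containers, one of them kept much denser than the others, is taken from the quasipolynomial bound for corners of Jaber, Liu, Lovett, Ostuni and Sawhney~\cite{JLLOS}. Our Proposition~\ref{prop:count} is a version of their counting argument, which builds on Kelley and Meka~\cite{KM} and Kelley, Lovett and Meka~\cite{KLM}. We include a short proof of it.

The new ingredients are Theorem~\ref{thm:ap} and the analysis of sated systems in Sections~\ref{sec:sated} and~\ref{sec:struct}. Theorem~\ref{thm:ap} takes the place of the inverse theorems used in~\cite{BKLM}. It is an analogue of Bogolyubov's classical theorem that convolutions are almost periodic, and its proof was suggested by quantum de Finetti theorems such as those in~\cite{LNR}. We use only elementary linear algebra and probability.

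\section{Some preliminaries from combinatorics}

For a word $x\in[3]^n$ let $S_i(x)$ be the set of coordinates at which $x$ has the letter $i$. A function of $S_i(x)$ alone is \textbf{insensitive} to exchanges of the other two letters.

An \textbf{$m$-dimensional subspace} is a map $V:[3]^m\to[3]^n$ of the following kind. There are disjoint nonempty sets $I_1,\ldots,I_m\subseteq[n]$ such that $V(y)$ equals $y_r$ on $I_r$, and the remaining letters of $V(y)$ do not depend on $y$. Subspaces take lines to lines, and $S_i(V(y))$ is determined by $S_i(y)$. We write $W[V]$ for the average of $W(V(y))$ over $y\in[3]^m$.

Distances between distributions are always in total variation. Implied constants are absolute unless indicated otherwise.

\begin{lem}[Random restrictions]\label{lem:restrict}
Let $h\le n/2$. Choose an injection $\iota:[h]\to[n]$ uniformly at random, and independent uniform letters outside its image. Let $\phi:[3]^h\to[3]^n$ be the resulting subspace, with $I_r=\{\iota(r)\}$. For each fixed $y$, the distribution of $\phi(y)$ is within $2h/\sqrt n$ of uniform.
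\end{lem}

\textbf{Proof}\quad Take a uniform word of length $n'$ and overwrite a random coordinate with $i$. The result has density $3|S_i|/n'$, which has mean $1$ and variance $2/n'$. So it is within $1/\sqrt{n'}$ of uniform. Apply this $h$ times, each time to the coordinates not yet chosen. \qed

\section{Some preliminaries from probability}

Let $P$ be a nonempty finite set. We add multisets on $P$ by adding multiplicities, and regard subsets and points of $P$ as multisets. Sums over a multiset count multiplicity. The letter $p$ denotes a point of $P$, and averages over $p$ are uniform.

Let $\pi_\la$ be the \textbf{Poisson distribution} on multisets: the multiplicities are independent Poisson variables of mean $\la/|P|$. Every multiset has positive probability. Sums of independent Poisson multisets are Poisson, and colouring the points of a Poisson multiset independently splits it into independent Poisson multisets. For $s\sim\pi_\la$ we have the Mecke formula
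\begin{equation}\label{eq:mecke}
\E\sum_{p\in s}\Phi(s-p,p)=\la\,\E_{s,p}\Phi(s,p).
\end{equation}
See~\cite{LP} for these standard facts. For a multiset $B$ we write $T_B\psi(s):=\psi(s+B)$.

\begin{lem}[Adding points]\label{lem:add}
Let $P'\subseteq P$ with $|P'|\ge|P|/K$. Let $s\sim\pi_\la$, and let $B$ consist of $r$ uniform points of $P'$, all choices being independent. Then the distribution of $s+B$ is within $r\sqrt{K/\la}$ of $\pi_\la$. Also, $\pi_{\la+\la'}$ is within $\la'/\sqrt\la$ of $\pi_\la$.
\end{lem}

\textbf{Proof}\quad For $r=1$, by~\eqref{eq:mecke} the density of $s+B$ is the number of points in $P'$ divided by its mean. This has variance at most $K/\la$. Adding further independent points cannot increase distances, so the triangle inequality handles general $r$. For the last assertion add a Poisson number of uniform points of $P$. \qed

For the rest of this section and the next, fix $\La\ge\la\ge1$. Let $s\sim\pi_\La$ and $t\sim\pi_\la$ be independent, and let $\cH:=L^2(\pi_\La)$, with real scalars.

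\begin{lem}\label{lem:R}
Let $\varphi\in\cH$ be a bounded function of norm $1$, and define $R:L^2(P)\to\cH$ by
\[Rc(s):=\La^{-1}\sum_{p\in s}c(p)\varphi(s-p).\]
\begin{enumerate}
\item[(a)] For bounded $\psi$ we have $R^*\psi(p)=\langle\varphi,T_p\psi\rangle$.
\item[(b)] If $\Sigma'$ is a positive operator on $\cH$ of norm at most $\theta$ and trace at most $1$, then $\tr(R^*\Sigma'R)\le\theta\,\E_p\|T_p\varphi\|^2+\La^{-1}$.
\item[(c)] For bounded $\psi$ we have $\E_p|\E\, T_p\psi-\E\psi|^2\le\|\psi\|^2/\La$.
\end{enumerate}
\end{lem}

\textbf{Proof}\quad Part (a) is~\eqref{eq:mecke}. Applying that formula twice gives
\begin{equation}\label{eq:RR}
\|Rc\|^2=\E_{s,p}\,c(p)\varphi(s)Rc(s+p)=\La^{-1}\|c\|^2+\E_s\big(\E_p\,c(p)\varphi(s+p)\big)^2.
\end{equation}
So $R^*R=\La^{-1}I+\Gamma$, where $\Gamma$ is positive with trace $\E_p\|T_p\varphi\|^2$. Let $\beta_l$ be the eigenvalues of $\Gamma$. Then $RR^*=\sum_l(\beta_l+\La^{-1})v_l\otimes v_l$ for some orthonormal $v_l\in\cH$, and
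\[\tr(R^*\Sigma'R)=\sum_l(\beta_l+\La^{-1})\langle v_l,\Sigma'v_l\rangle\le\theta\,\tr\,\Gamma+\La^{-1}.\]
For (c) take $\varphi=1$. Then $Rc$ has mean $\E c$, and variance $\|c\|^2/\La$ by~\eqref{eq:RR}. Hence
\[\E_p\,c(p)(\E\,T_p\psi-\E\psi)=\langle Rc-\E c,\psi\rangle\le\|c\|\|\psi\|/\sqrt\La\]
for every $c$. \qed

The \textbf{convolution} of two bounded functions on multisets is
\[(g*h)(\s):=\E\big(g(s)h(t)\,\big|\,s+t=\s\big).\]
When $\la$ is much smaller than $\La$, its translates can be compared with those of a simpler function.

\begin{lem}\label{lem:conv}
Let $g,h$ take values in $[0,1]$. Put $G:=g*h$ and $F(s):=\E_t\,g(s+t)h(t)$. For every multiset $B$,
\[\|T_BG-G\|_{L^2(\pi_{\La+\la})}\le\big(\|T_BF-F\|_\cH^2+O(\la/\sqrt\La)\big)^{1/2}+|B|\la/\La.\]
\end{lem}

\textbf{Proof}\quad Given $s+t$, each of its points belongs to $t$ independently with probability $\la/(\La+\la)$. With probability at least $1-|B|\la/\La$ no point of $B$ is assigned to $t$. Thus $|T_BG-(T_Bg)*h|\le|B|\la/\La$ everywhere.

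Put $g':=T_Bg-g$. Splitting $\s$ twice independently gives
\[\|g'*h\|^2=\E\,g'(s_0+t_2)h(t_1+t_3)\,g'(s_0+t_1)h(t_2+t_3),\]
where $s_0,t_1,t_2,t_3$ are independent and Poisson, with respective parameters $\La^2$, $\La\la$, $\La\la$, $\la^2$ divided by $\La+\la$. By Lemma~\ref{lem:add}, at a cost of $O(\la/\sqrt\La)$ we may take $s_0\sim\pi_\La$, $t_1,t_2\sim\pi_\la$ and $t_3=\emptyset$. The expression then becomes $\E_s(\E_t\,g'(s+t)h(t))^2=\|T_BF-F\|^2$. \qed

\section{Almost periodicity of convolutions}

Given $K$, call a pair $(P',q)$ \textbf{admissible} if $P'\subseteq P$, $|P'|\ge|P|/K$, and $q$ is an integer with $1\le q\le K$. The next theorem will provide subspaces of polynomial dimension on which many convolutions are nearly constant.

\begin{thm}[Almost periodicity]\label{thm:ap}
There is an absolute integer $C_1$ with the following property. Let $J\ge1$ and $m\ge2$ be integers, let $0<\tau<1/2$, and suppose that
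\[K\ge m^{(J/\tau)^{C_1}},\qquad\la\ge K^{100},\qquad\La\ge\la^4.\]
Let $G_r=g_r*h_r$ for $r\le J$, where $g_r,h_r$ take values in $[0,1]$. Then there is an admissible pair $(P',q)$ such that
\[\E|G_r(\s+B)-G_r(\s)|\le\tau\]
for all $r\le J$ and all integers $0\le v\le m$. Here $\s\sim\pi_{\La+\la}$, and $B$ consists of $vq$ uniform points of $P'$, all chosen independently.
\end{thm}

The operators $T_p$ are not unitary, so we cannot simply diagonalize them. However, they nearly preserve a suitable finite-dimensional space, and act on it almost orthogonally. The important feature of the next lemma is that the error in (b) is a negative power of $\la$, while the dimension does not depend on $\la$. We write $O^*(x)$ for a quantity of size at most $\theta^{-O(1)}x$.

\begin{lem}[An almost invariant space]\label{lem:inv}
Let $0<\theta<1/2$. There are orthonormal $u_1,\ldots,u_d\in\cH$, with $d\le1/\theta$ and $|u_i|\le\theta^{-1/2}$ everywhere, for which the following hold. Let $\Pi$ be the projection onto their span, and let $u:=(u_1,\ldots,u_d)$.
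\begin{enumerate}
\item[(a)] Each $F_r(s):=\E_t\,g_r(s+t)h_r(t)$ satisfies $\|F_r-\Pi F_r\|^2\le2J\theta$.
\item[(b)] For at least half of the points $p$ there is an orthogonal $d\times d$ matrix $U_p$ with $\|T_pu-U_pu\|=O^*(\la^{-1/4})$.
\end{enumerate}
\end{lem}

\textbf{Proof}\quad Consider the positive operator
\[\Sigma:=J^{-1}\sum_{r\le J}\E_t\,(T_tg_r)\otimes(T_tg_r)\]
on $\cH$. Its trace is at most $1$, so fewer than $1/\theta$ of its eigenvalues exceed $\theta$. We can therefore choose $\theta'\in[\theta,2\theta]$ with no eigenvalue in $(\theta',\theta'+\theta^2/2]$. Let $\kappa_1,\ldots,\kappa_d$ be the eigenvalues exceeding $\theta'$, with orthonormal eigenfunctions $u_i$. The equation $\kappa_iu_i=\Sigma u_i$ and Cauchy-Schwarz give $|u_i|\le\kappa_i^{-1/2}$. If $\psi$ is a unit vector orthogonal to every $u_i$, then
\[\langle\psi,F_r\rangle^2\le\E_t\langle\psi,T_tg_r\rangle^2\le J\langle\psi,\Sigma\psi\rangle\le2J\theta,\]
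which proves (a).

Lemma~\ref{lem:R}(c), applied to $u_iu_j$, gives
\begin{equation}\label{eq:iso}
\E_p\big|\langle T_pu_i,T_pu_j\rangle-1_{i=j}\big|=O^*(\La^{-1/2}).
\end{equation}
Now fix $i$, and let $R$ be the operator of Lemma~\ref{lem:R} with $\varphi=u_i$. The distribution of $t+p$ is within $\la^{-1/2}$ of that of $t$, so
\[\tr(R^*\Sigma R)=J^{-1}\sum_r\E_{t,p}\langle u_i,T_{t+p}g_r\rangle^2\ge\kappa_i-\la^{-1/2}.\]
On the other hand, $\Sigma=\Sigma'+\sum_{j\le d}(\kappa_j-\theta')u_j\otimes u_j$, where $\Sigma'$ is positive with norm at most $\theta'$ and trace at most $1$. Lemma~\ref{lem:R} and~\eqref{eq:iso} give
\[\tr(R^*\Sigma R)\le\theta'+O^*(\La^{-1/2})+\sum_{j\le d}(\kappa_j-\theta')\,\E_p\langle u_i,T_pu_j\rangle^2.\]
Comparing these two bounds and summing over $i\le d$, we obtain
\[\sum_{j\le d}(\kappa_j-\theta')\big(1-\E_p\|\Pi T_pu_j\|^2\big)\le O^*(\la^{-1/2}).\]
By~\eqref{eq:iso} we may replace the $1$ here by $\E_p\|T_pu_j\|^2$. All the terms are then nonnegative, and $\kappa_j-\theta'\ge\theta^2/2$, so
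\begin{equation}\label{eq:leak}
\E_p\|T_pu_j-\Pi T_pu_j\|^2=O^*(\la^{-1/2})\qquad\hbox{for each }j.
\end{equation}

Define a matrix $M_p$ by $\Pi T_pu=M_pu$. We give matrices the Hilbert-Schmidt norm, so that $\|Mu\|=\|M\|$. The entries of $M_pM_p^{\mathsf T}$ are $\langle\Pi T_pu_i,\Pi T_pu_j\rangle$. Hence \eqref{eq:iso} and~\eqref{eq:leak} give $\E_p\|M_pM_p^{\mathsf T}-I\|=O^*(\la^{-1/2})$. By polar decomposition there is an orthogonal $U_p$ with $\|M_p-U_p\|\le\|M_pM_p^{\mathsf T}-I\|$. Thus $\E_p\|T_pu-U_pu\|=O^*(\la^{-1/4})$, and (b) follows from Markov's inequality. \qed

\textbf{Proof of Theorem~\ref{thm:ap}}\quad Apply Lemma~\ref{lem:inv} with $\theta:=(\tau/4)^4/J$. If $C_1$ is large, then $K$ exceeds $m$ and every fixed power of $1/\theta$ that occurs below. We first find an admissible pair for which
\begin{equation}\label{eq:uper}
\E|u(s+B)-u(s)|\le4\theta
\end{equation}
for all $v\le m$. If $d=0$, take $(P,1)$.

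Otherwise, for $0<\rho<1$ the orthogonal group splits into at most $n(\rho):=\lceil2d/\rho\rceil^{d^2}$ classes of diameter at most $\rho$. Put $\rho_1:=\theta/m$ and $\rho_2:=\rho_1/n(\rho_1)$. Then $n(\rho_2)\le m^{\theta^{-O(1)}}$, so $2n(\rho_2)\le K$ when $C_1$ is large. In particular $\rho_2\ge1/K$.

By the pigeonhole principle and Lemma~\ref{lem:inv}(b), there are an orthogonal matrix $U$ and a set $P'$ of size at least $|P|/K$ such that
\[\|T_pu-Uu\|\le\rho_2+O^*(\la^{-1/4})\le2\rho_2\qquad\hbox{for all }p\in P'.\]
Two of the powers $U^0,\ldots,U^{n(\rho_1)}$ lie in the same class at scale $\rho_1$. Hence $\|U^q-I\|\le\rho_1$ for some $1\le q\le n(\rho_1)$. The pair $(P',q)$ is admissible.

Let $B_l$ consist of the first $l$ points of $B$, where $l\le vq\le K^2$. By Lemma~\ref{lem:add}, $s+B_l$ is within $K^3/\sqrt\La$ of $\pi_\La$. Since $|u|\le1/\theta$, it follows that for $l<vq$
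\[\E|u(s+B_{l+1})-Uu(s+B_l)|\le2\rho_2+2\theta^{-1}K^3/\sqrt\La\le3\rho_2.\]
Summing over $l$ gives $\E|u(s+B)-U^{vq}u(s)|\le3mq\rho_2\le3\theta$. Also $\|U^{vq}-I\|\le m\rho_1=\theta$. This proves~\eqref{eq:uper}.

Now $\Pi F_r$ is the inner product of $u$ with a vector of length at most $1$. The remainder $F_r-\Pi F_r$ has norm at most $\sqrt{2J\theta}$ and is bounded by $1+1/\theta$. Using Lemma~\ref{lem:add} once more,
\[\E|F_r(s+B)-F_r(s)|\le4\theta+2\sqrt{2J\theta}+O^*(K^3/\sqrt\La)\le8\sqrt{J\theta}.\]
Since $0\le F_r\le1$, the same bound holds for $\E_B\|T_BF_r-F_r\|^2$. By Lemma~\ref{lem:conv} and Jensen's inequality,
\[\E|G_r(\s+B)-G_r(\s)|\le\big(8\sqrt{J\theta}+O(1/\la)\big)^{1/2}+K^2\la/\La\le4(J\theta)^{1/4}=\tau.\]
\qed

\section{Systems and sated systems}\label{sec:sated}

It suffices to prove Theorem~\ref{thm:main} when $L:=\log(1/\delta)\ge1$. Let $\eps>0$ be a sufficiently small absolute constant. Implied constants do not depend on $\eps$. Set
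\[\eta:=\eps/L^2,\qquad\zeta:=\eps^2\eta^2,\qquad L_1:=3L/\eta,\qquad L_2:=2L/\eta^2,\]
\[J:=\lceil\exp(L^8/\eps^4)\rceil,\qquad Q:=7000J^{4C_1}.\]
Since $L_1L_2=6L^8/\eps^3$, each error of size $O(1/J)$ below is at most
\begin{equation}\label{eq:negl}
\zeta\exp(-10^{13}L_1L_2)
\end{equation}
once $\eps$ is small enough. We call such errors \textbf{negligible}.

\begin{dfn}[Systems]
A \textbf{system} of dimension $n$ consists of functions $X_1,X_2,X_3$ from the subsets of $[n]$ to $[0,1]$, and a function $f$ on $[3]^n$, such that
\[0\le f(x)\le X_1(S_1(x))X_2(S_2(x))X_3(S_3(x))\]
and the set $\{f>0\}$ contains no line.
\end{dfn}

The pull-back of a system through a subspace is again a system. For $e\subseteq[3]$ put $X_e(x):=\prod_{i\in e}X_i(S_i(x))$, with $X_\emptyset=1$. Taking expectations under the uniform measure, let
\[a:=\E f,\qquad c_e:=\E X_e,\qquad b_i:=c_{\{i\}}.\]

Give $e=\{1,2\}$ the weight $w_e:=\eta$, give each of the other six proper subsets of $[3]$ the weight $w_e:=\eta^2$, and choose $w_{[3]}$ so that the weights sum to $1$. The \textbf{score} of the system is
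\[\Psi:=\frac{a}{\prod_ec_e^{w_e}}=\frac a{c_{[3]}}\prod_e\Big(\frac{c_{[3]}}{c_e}\Big)^{w_e},\]
or zero if $a=0$. Every factor on the right is at most $1$. Hence $\Psi\le1$. If $\Psi\ge\delta$, then the first factor and the factor with $e=\emptyset$ show that
\begin{equation}\label{eq:lower}
c_e\ge a\ge\delta^{1+1/\eta^2}\ge\exp(-L_2)\qquad\hbox{for all }e.
\end{equation}
We will also need the numbers $\eta_i:=\sum_{e\not\ni i}w_e$, which are
\[\eta_1=\eta_2=4\eta^2,\qquad\eta_3=\eta+3\eta^2.\]
The larger value of $\eta_3$ is what will keep $X_3$ relatively dense.

\begin{dfn}[Sated systems]
A system with score $\Psi$ is \textbf{$m$-sated} if $\Psi\ge\delta$ and every system of dimension $m$ has score at most $(1+\zeta)\Psi$.
\end{dfn}

\begin{thm}\label{thm:nosated}
If $m\ge2$ and $n\ge m^Q$, then there is no $m$-sated system of dimension $n$.
\end{thm}

\textbf{Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:nosated}}\quad Put $n_l:=2^{Q^l}$ and $l_0:=\lceil2L/\zeta\rceil$. Suppose that $N\ge n_{l_0}$ and that $[3]^N$ has a line-free subset of density at least $\delta$. By averaging, so does $[3]^{n_{l_0}}$. Its indicator function, with every $X_i=1$, is a system of score at least $\delta$.

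Theorem~\ref{thm:nosated} allows us to pass from dimension $n_l$ to dimension $n_{l-1}$ while multiplying the score by more than $1+\zeta$. After $l_0$ steps the score exceeds $1$, which is impossible. Finally, $\log\log n_{l_0}\le l_0\log Q=O_\eps(L^5\cdot L^8)$. \qed

From now on we fix an $m$-sated system of dimension $n\ge m^Q$, with $m\ge2$, and aim to find a line in $\{f>0\}$. The letter $W$ stands for any of the nine functions $f$ and $X_e$, and $\overline W$ for its mean $a$ or $c_e$. Satedness has the following basic consequence.

\begin{lem}\label{lem:const}
Let $V$ be a random $m$-dimensional subspace of $[3]^n$, and let $y\in[3]^m$ be uniform and independent of $V$. If the distribution of $V(y)$ is within $O(1/J)$ of uniform, then
\[\E\big|W[V]-\overline W\big|=O(\eps)\overline W.\]
\end{lem}

\textbf{Proof}\quad Put $z:=f[V]/a$ and $z_e:=X_e[V]/c_e$, so that $z_\emptyset=1$. By~\eqref{eq:negl} and~\eqref{eq:lower}, each of these has mean $1+O(\zeta)$. Satedness, applied to the pull-back through $V$, gives
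\[z\le(1+\zeta)\prod_ez_e^{w_e}.\]
Fix a nonempty $e'$. Move weight $\eta^2$ from each of $z_{e'}$ and $z_\emptyset$ to their geometric mean $\sqrt{z_{e'}}$, and apply the weighted AM-GM inequality. This gives
\[\prod_ez_e^{w_e}\le\sum_ew_ez_e-\eta^2(\sqrt{z_{e'}}-1)^2.\]
Taking expectations, we find $\E(\sqrt{z_{e'}}-1)^2=O(\zeta/\eta^2)=O(\eps^2)$. Hence $\E|z_{e'}-1|=O(\eps)$ by Cauchy-Schwarz.

The same inequalities give $(z-1)_+\le\zeta+2\sum_ew_e|z_e-1|$. Since $\E z=1+O(\zeta)$, it follows that $\E|z-1|=O(\eps)$. \qed

\section{Equidistribution in a sated system}\label{sec:struct}

We now pass to a small subcube and describe three bipartite graphs inside it. Put
\[K:=m^{J^{4C_1}},\quad\ell:=K^{100},\quad P:=[\ell^{33}],\quad(\la_1,\la_2,\la_3):=(\ell^{16},\ell^4,\ell).\]
Then $n\ge\ell^{70}$ and $K\ge\max(J,m)$. Let $\phi:[3]^P\to[3]^n$ be a subspace as in Lemma~\ref{lem:restrict}, and pull the system back through $\phi$. We keep the names $f$ and $X_i$ for the pulled-back functions. The numbers $a$, $b_i$, $c_e$ and $\Psi$ still refer to the original system.

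Call a multiset \textbf{proper} if it has no repeated point and has fewer than $|P|/2$ points. From here on $\{i,j,k\}=[3]$.

\begin{dfn}[Faces]
The $i$-th \textbf{face} is the probability space of independent pairs $s_j\sim\pi_{\la_j}$, $s_k\sim\pi_{\la_k}$. We write $\s:=s_j+s_k$. If $\s$ is proper, the pair represents the word that has $j$ on $s_j$, $k$ on $s_k$, and $i$ on the rest of $P$.
\end{dfn}

On this face the system gives the functions
\[X_j(s_j),\qquad X_k(s_k),\qquad X_i^*(\s):=X_i(P\setminus\s),\qquad f(s_j,s_k).\]
We define each of the first three to be zero when its argument is not proper, and $f$ to be zero when $\s$ is not proper. We define $X_e$ on the face as the corresponding product of the first three. Then $f\le X_jX_kX_i^*$ everywhere. The function $X_j(s_j)$ is the same on both faces in which $s_j$ appears. Put $b'_j:=\E X_j(s_j)$.

An admissible pair $(P',q)$ determines a random subspace of the face, as follows. Independently of $(s_j,s_k)$, choose blocks $B_1,\ldots,B_m$, each consisting of $q$ independent uniform points of $P'$. For $y\in[3]^m$ let
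\[V(y):=\Big(s_j+\sum_{r:\,y_r=j}B_r,\ \ s_k+\sum_{r:\,y_r=k}B_r\Big).\]
As before, $W[V]$ denotes the average of $W(V(y))$. This construction has two properties.
\begin{enumerate}
\item[(V1)] With probability $1-O(1/K)$ the multiset $\s+\sum_rB_r$ is proper. In that case $V$ represents an $m$-dimensional subspace of $[3]^P$.
\item[(V2)] For each $y$, the distribution of $V(y)$ is within $O(1/K)$ of that of $(s_j,s_k)$.
\end{enumerate}
For (V1), the expected number of points is at most $3\ell^{16}$, and the expected number of coincident pairs is $O(1/\ell)$. Property (V2) follows from Lemma~\ref{lem:add}, because the blocks have at most $K^2$ points in all.

\begin{lem}\label{lem:frame}
We can choose $\phi$ so that $\E|W[V]-\overline W|=O(\eps)\overline W$ for every face, every $W$ and every admissible pair.
\end{lem}

\textbf{Proof}\quad Fix a face and a function $W$. For each $\phi$, choose an admissible pair that maximizes the left-hand side. Now take $\phi$ at random and consider the random subspace $\phi\circ V$, replacing $V$ by an arbitrary subspace on the exceptional event in (V1).

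By (V1) and (V2), given $\phi$, a random point of $V$ is within $O(1/K)$ of a distribution on $[3]^P$ that does not depend on $\phi$. By Lemma~\ref{lem:restrict}, a random point of $\phi\circ V$ is therefore within $O(1/K)$ of uniform. Lemma~\ref{lem:const} shows that the maximum has mean $O(\eps)\overline W$ over $\phi$. Divide by $\overline W$, sum over the three faces and nine functions, and choose $\phi$ for which the sum is at most its mean. \qed

Fix this $\phi$. On a given face, call $H$ a \textbf{test function} if
\[H=\Phi(G_1(\s),\ldots,G_J(\s)),\]
where each $G_r$ is the convolution of a function of $s_j$ with a function of $s_k$, both with values in $[0,1]$, and $\Phi:[0,1]^J\to[0,1]$ is $J$-Lipschitz in each variable. Our main structural result is that the whole system is nearly independent of such functions.

\begin{thm}[Equidistribution]\label{thm:equi}
On each face, for every $W$ and every test function $H$,
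\[\E(WH)=\overline W\,(\E H+O(\eps)).\]
\end{thm}

\textbf{Proof}\quad The larger of $\la_j,\la_k$ is at least the fourth power of the smaller. So Theorem~\ref{thm:ap} applies to $G_1,\ldots,G_J$ with $\tau=J^{-3}$. Let $V$ be built from the resulting admissible pair, and let $\s_y$ be the sum of the two components of $V(y)$.

For each $y$, the multiset $\s_y$ is $\s$ plus at most $m$ blocks. Hence $\E|H(\s_y)-H(\s)|\le J^2\tau=1/J$. Using (V2) and averaging over $y$,
\[\E(WH)=\E\big(W(V(y))H(\s_y)\big)+O(1/J)=\E\big(W[V]H(\s)\big)+O(1/J).\]
Now apply Lemma~\ref{lem:frame}. The remaining error is negligible by~\eqref{eq:lower}. \qed

Taking $H=1$ shows that each $W$ has mean $(1+O(\eps))\overline W$ on each face. In particular $b'_j=(1+O(\eps))b_j$. The next two consequences are the ones we need. Put
\[\alpha:=\frac{a}{b_1b_2b_3}.\]

\begin{lem}\label{lem:indep}
For every $e$ we have $c_e\ge(1-O(\eps))\prod_{i\in e}b_i$. Consequently
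\begin{equation}\label{eq:score}
\Psi\le(1+O(\eps))\,\alpha\, b_1^{\eta_1}b_2^{\eta_2}b_3^{\eta_3}.
\end{equation}
\end{lem}

\textbf{Proof}\quad There is nothing to prove for $|e|\le1$. On the $i$-th face, $X_j$ and $X_k$ are independent. So $c':=c_{\{j,k\}}$ equals $(1+O(\eps))b_jb_k$.

For $e=[3]$, let $G:=X_j*X_k$ and $Z:=G(\s)/c'$, so that $\E Z=1+O(\eps)$. The function $H:=\min(1,(Z-1)_+/\eps)$ is a test function, by~\eqref{eq:lower}. Since $\E(X_jX_kH)=\E(GH)$, Theorem~\ref{thm:equi} gives $\E((Z-1)H)=O(\eps)$. Now $(Z-1)_+\le(Z-1)H+\eps$, so $\E\min(Z,1)\ge1-O(\eps)$. The function $\min(Z,1)$ is also a test function, and therefore
\[(1+O(\eps))c_{[3]}\ge\E(X_i^*G)\ge c'\,\E\big(X_i^*\min(Z,1)\big)\ge(1-O(\eps))c'b_i.\]
For~\eqref{eq:score}, note that $\sum_{e\ni i}w_e=1-\eta_i$. \qed

Theorem~\ref{thm:equi} does not prevent $X_i^*$ from being unusually dense on some very small rectangles. It does allow us to remove all such rectangles cheaply.

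\begin{lem}[Trimming]\label{lem:trim}
On the $i$-th face there are functions $0\le\widetilde X_i(\s)\le X_i^*(\s)$ and $0\le f_i\le f$ such that
\[f_i\le X_jX_k\widetilde X_i,\qquad\E f_i\ge(1-O(\sqrt\eps))a,\]
and such that for all $g,h$ with values in $[0,1]$,
\begin{equation}\label{eq:spread}
\E\big(\widetilde X_i(\s)g(s_j)h(s_k)\big)\le(1+\sqrt\eps)\,b_i\,\E g\,\E h+1/J.
\end{equation}
\end{lem}

\textbf{Proof}\quad Start with $Y_0:=X_i^*$. If $Y_{r-1}$ violates~\eqref{eq:spread} for some $g,h$, put $G_r:=g*h$ and $Y_r:=Y_{r-1}(1-G_r)$. Then
\[\E Y_{r-1}-\E Y_r=\E(Y_{r-1}G_r)>(1+\sqrt\eps)b_i\,\E G_r+1/J.\]
So the process stops after fewer than $J$ steps. Its outcome is $\widetilde X_i=X_i^*(1-H)$, where $H:=1-\prod_r(1-G_r)$ is a test function.

Sum the last display over $r$ and use $H\le\sum_rG_r$. This gives
\[\E(X_i^*H)\ge(1+\sqrt\eps)b_i\,\E H.\]
By Theorem~\ref{thm:equi} the left-hand side is $b_i(\E H+O(\eps))$, so $\E H=O(\sqrt\eps)$. Put $f_i:=f\cdot(1-H)$. The same theorem, applied to $f$, gives the lower bound on $\E f_i$. \qed

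Taking $g=X_j$ and $h=X_k$ in~\eqref{eq:spread} shows that $\alpha\le1+O(\sqrt\eps)$. Combining this with~\eqref{eq:score} and $\Psi\ge\delta$, we get $\alpha\ge\delta/2$ and $b_3^\eta\ge b_3^{\eta_3}\ge\delta/4$. Together with~\eqref{eq:lower}, these give
\begin{equation}\label{eq:sizes}
\alpha\ge\exp(-2L),\qquad b_3\ge\exp(-L_1),\qquad b_1,b_2\ge\exp(-L_2).
\end{equation}

\section{Finding a line in a sated system}

The last ingredient is a statement about weighted tripartite graphs. In it, the thresholds $\gamma_i$ do not depend on $L_2$, and $\gamma_3$ does not depend on $L_1$ either. This is what allowed us to choose our parameters without circularity.

\begin{prop}[Sparse counting lemma]\label{prop:count}
Let $\eps_0:=10^{-4}$ and $C_0:=10^6$. Let $1\le L\le L_1$, $L_2\ge LL_1$ and $\alpha\ge\exp(-2L)$, and put
\[\gamma_1=\gamma_2:=\exp(-C_0LL_1),\qquad\gamma_3:=\exp(-C_0L^2),\qquad\gamma:=\exp(-C_0^2L_1L_2).\]
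Let $\Omega_1,\Omega_2,\Omega_3$ be countable probability spaces, and let $F_i$ be a nonnegative function on $\Omega_j\times\Omega_k$ for each $i$. Suppose that the following hold, where $g:\Omega_j\to[0,1]$ and $h:\Omega_k\to[0,1]$ are arbitrary.
\begin{enumerate}
\item[(i)] $\E F_i\ge(1-\eps_0)\alpha$ for each $i$.
\item[(ii)] $\E(F_igh)\le(1+\eps_0)\alpha\,\E g\,\E h$ for each $i$, whenever $\E g\ge\gamma_j$ and $\E h\ge\gamma_k$.
\item[(iii)] $F_3\le\exp(L_1)$, and for $i=1,2$ there is $\nu_i$ with $F_i\le\nu_i\le\exp(L_2)$ and $\E(\nu_igh)\le2\,\E g\,\E h+\gamma$.
\end{enumerate}
Then there are $u_i\in\Omega_i$ with $F_1(u_2,u_3)F_2(u_1,u_3)F_3(u_1,u_2)>0$.
\end{prop}

\textbf{Proof}\quad We write $\mu$ for all the measures. Put $M:=\exp(L_2)$, $\alpha':=(1+\eps_0)\alpha$ and $r:=\lceil4L/\eps_0\rceil$, and let $q$ be an even integer in $[5L_1,7L_1]$. Taking logarithms, one checks that
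\[(7/\alpha)^{1/r}\le\exp(\eps_0),\qquad3^r\gamma_3\le\alpha^r,\qquad\gamma\le\gamma_1(\alpha\gamma_1/M)^r,\]
\[2\gamma_17^{10q}\le\alpha^{20q},\qquad2\gamma M^{20q+1}\le\alpha^{20q}.\]
In the first three steps, $F$ is either $F_1$ or $F_2$, defined on $\Omega\times\Omega_3$, and $\nu$ is its majorant. Let
\[Y(u,u'):=\E_{v\in\Omega_3}F(u,v)F(u',v).\]

\textbf{Step 1.}\quad We claim that $Z:=\{Y>(1+4\eps_0)\alpha^2\}$ has measure at most $2\gamma_1$. Let $Z_{u'}:=\{u:(u,u')\in Z\}$ and $D:=\{u':\mu(Z_{u'})\ge\gamma_1\}$. It suffices to rule out $\mu(D)\ge\gamma_1$, so suppose that this holds.

For $u'\in D$ let $\rho(u',v)$ be the average of $F(u,v)$ over $u\in Z_{u'}$, and set $\rho=0$ for other $u'$. Then
\begin{equation}\label{eq:big}
\E_{u',v}F(u',v)\rho(u',v)>(1+4\eps_0)\alpha^2\mu(D).
\end{equation}
Fix $u'\in D$. By (ii), the set of $v$ with $\rho>\alpha'$ has measure less than $\gamma_3$. By (iii), the set of $v$ with $\rho>3$ has measure at most $\gamma/\gamma_1$. Therefore
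\[\E_v\rho^r\le\alpha'^r+3^r\gamma_3+M^r\gamma/\gamma_1\le3\alpha'^r.\]
Expanding the power writes $\rho^r$ as an average of products of a function of $u'$ and a function of $v$. These are nonnegative, and bounded by $\gamma_1^{-r}$ and $M^r$ respectively. So (iii) gives
\[\E(\nu\rho^r)\le2\,\E\rho^r+\gamma(M/\gamma_1)^r\le7\alpha'^r\mu(D).\]
By H\"older's inequality and (ii),
\[\E(F\rho)\le\E(F1_D)^{1-1/r}\,\E(\nu\rho^r)^{1/r}\le\alpha'^2(7/\alpha')^{1/r}\mu(D)\le(1+4\eps_0)\alpha^2\mu(D).\]
This contradicts~\eqref{eq:big}, and proves the claim.

\textbf{Step 2.}\quad By (iii), we have $\E_v\nu(u',v)\le3$ outside a set of $u'$ of measure $\gamma$. For each such $u'$, (iii) with the function $\nu(u',\cdot)/M$ on $\Omega_3$ shows that $\mu\{u:Y(u,u')>7\}\le\gamma M$. Thus $\mu\{Y>7\}\le2\gamma M$. Since $Y\le M^2$, Step 1 now gives
\begin{equation}\label{eq:moment}
\E Y^{10q}\le3\big((1+4\eps_0)\alpha^2\big)^{10q}.
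\end{equation}

\textbf{Step 3.}\quad By enlarging $g$ if necessary, (ii) implies that
\begin{equation}\label{eq:side}
\E(F_ig)\le\alpha'(\E g+\gamma_1)
\end{equation}
for any $g$ with values in $[0,1]$ on a factor $\Omega_1$ or $\Omega_2$ of the domain of $F_i$. Let $d(u):=\E_vF(u,v)$, $\Omega':=\{d\ge0.99\alpha\}$ and $\beta:=1-\mu(\Omega')$. Then (i) and~\eqref{eq:side} give
\[(1-\eps_0)\alpha\le\alpha'(1-\beta+\gamma_1)+0.99\alpha\beta,\]
so $\beta\le0.03$.

Give $\Omega'$ the conditional measure. On it, put
\[\Delta(u,v):=\frac{F(u,v)}{d(u)}-1,\qquad Y_0(u,u'):=\E_v\Delta(u,v)\Delta(u',v)=\frac{Y(u,u')}{d(u)d(u')}-1.\]
Every moment of $Y_0$ is nonnegative, because
\begin{equation}\label{eq:psd}
\E Y_0^l=\E_{v_1,\ldots,v_l}\Big(\E_u\prod_{b\le l}\Delta(u,v_b)\Big)^2.
\end{equation}
Keeping one term of the binomial expansion and using~\eqref{eq:moment},
\[10^q\,\E Y_0^q\le\binom{10q}q\E Y_0^q\le\E(1+Y_0)^{10q}\le4\Big(\frac{1+4\eps_0}{0.99^2}\Big)^{10q}\le4\cdot1.25^q.\]
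Hence $\E Y_0^q\le\exp(-q)$.

\textbf{Step 4.}\quad Step 3 gives $\Omega_1'$ and $\Delta_2$ from $F_2$, and $\Omega_2'$ and $\Delta_1$ from $F_1$. On $\Omega_1'\times\Omega_2'$ put
\[\Theta(u_1,u_2):=\E_v\Delta_2(u_1,v)\Delta_1(u_2,v).\]
Expanding $\Theta^q$ and applying Cauchy-Schwarz and~\eqref{eq:psd}, we obtain $\E\Theta^q\le\exp(-q)$.

Suppose that the conclusion fails. Then $\E_vF_2(u_1,v)F_1(u_2,v)=0$, and hence $\Theta=-1$, at every point of $\Omega_1'\times\Omega_2'$ where $F_3>0$. It follows that
\[\E(F_31_{\Omega_1'\times\Omega_2'})\le\exp(L_1-q)\le\exp(-4L).\]
However, (i) and~\eqref{eq:side} show that the left-hand side is at least
\[(1-\eps_0)\alpha-2\alpha'(0.03+\gamma_1)\ge0.9\exp(-2L).\]
This is a contradiction. \qed

\textbf{Proof of Theorem~\ref{thm:nosated}}\quad We continue with the notation of Section~\ref{sec:struct}. Let $\Omega_j$ be the set of multisets on which $X_j>0$, with the probability measure $X_j\pi_{\la_j}/b'_j$. On $\Omega_j\times\Omega_k$ define
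\[F_i:=\frac{f_i}{b_iX_jX_k},\qquad\nu_i:=\frac{\widetilde X_i(s_j+s_k)}{b_i},\]
so that $F_i\le\nu_i\le1/b_i$. We check the hypotheses of Proposition~\ref{prop:count}.

The bound on $\alpha$ is in~\eqref{eq:sizes}. Condition (i) holds because
\[\E F_i=\frac{\E f_i}{b_ib'_jb'_k}\ge(1-O(\sqrt\eps))\alpha.\]
Condition (iii) follows from~\eqref{eq:sizes} and from~\eqref{eq:spread} applied to $X_jg$ and $X_kh$. The additive error there becomes $1/(Jb_ib'_jb'_k)$, which is at most $\gamma$ by~\eqref{eq:negl}.

Suppose that (ii) fails for some $i$, $g$ and $h$. Let $\beta_j\ge\gamma_j$ and $\beta_k\ge\gamma_k$ be the means of $g$ and $h$ on $\Omega_j$ and $\Omega_k$, and put $\beta_i:=1$. Extend $g$ and $h$ by zero. The functions
\[X'_j:=X_jg,\qquad X'_k:=X_kh,\qquad X'_i(S):=\widetilde X_i(P\setminus S),\qquad f':=f_igh\]
form a system on $[3]^P$. Let $a'$ and $c'_e$ be the means of $f'$ and $X'_e$ on the $i$-th face. The failure of (ii) gives
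\[a'\ge(1+\eps_0-O(\eps))\,\alpha\prod_{l\le3}b_l\beta_l.\]
We also have
\[c'_e\le(1+O(\sqrt\eps))\prod_{l\in e}b_l\beta_l.\]
This follows from independence when $i\notin e$, and from~\eqref{eq:spread} when $i\in e$, since $1/J$ is negligible.

Let $V$ be the random subspace of this face built from the admissible pair $(P,1)$. Outside the exceptional event in (V1), satedness of the original system gives
\[f'[V]\le(1+\zeta)\Psi\prod_eX'_e[V]^{w_e}.\]
Take expectations, and use (V2) and H\"older's inequality. The errors $O(1/K)$ are negligible, so
\[a'\le(1+O(\sqrt\eps))\,\Psi\prod_{l\le3}(b_l\beta_l)^{1-\eta_l}.\]
Comparing our two bounds on $a'$ and using~\eqref{eq:score}, we conclude that
\[(1+\eps_0-O(\sqrt\eps))\prod_{l\le3}\beta_l^{\eta_l}\le1.\]
On the other hand, our choice of weights gives
\[\prod_{l\le3}\beta_l^{\eta_l}\ge\gamma_1^{8\eta^2}\gamma_3^{4\eta}=\exp(-24C_0\eps-4C_0\eps).\]
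These are incompatible when $\eps$ is small enough in terms of $\eps_0$ and $C_0$. So (ii) holds.

Proposition~\ref{prop:count} now provides $s_1,s_2,s_3$ with $f_i(s_j,s_k)>0$ for every $i$. All three pairwise sums are then proper. Hence $s_1,s_2,s_3$ are disjoint subsets of $P$ of total size less than $3|P|/4$, and
\[I:=P\setminus(s_1\cup s_2\cup s_3)\]
is nonempty. The word represented by $(s_j,s_k)$ on the $i$-th face has the letter $l$ on $s_l$ for each $l\le3$, and the letter $i$ on $I$. These three words form a line in $\{f>0\}$, contrary to the definition of a system. \qed

\textbf{Remark}\quad The outer exponential in Theorem~\ref{thm:main} arises because each increase of the score replaces the dimension $n$ by $n^{1/Q}$. Even a constant value of $Q$ would only lower the exponent $13$ to $5$. To obtain a quasipolynomial $N_0$ in this way, one would need each step to reduce the dimension by only a quasipolynomial factor. For $k\ge4$ the analogues of our convolutions also depend on further set variables, and Theorem~\ref{thm:ap} does not apply to them. \fin

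\parskip 0pt

\begin{thebibliography}{99}

\bibitem{AS} M. Ajtai and E. Szemer\'edi. Sets of lattice points that form no squares. \emph{Studia Sci. Math. Hungar.}, 9:9--11, 1974.

\bibitem{Aus} T. Austin. Deducing the density Hales-Jewett theorem from an infinitary removal lemma. \emph{J. Theoret. Probab.}, 24:615--633, 2011.

\bibitem{BKLM} A. Bhangale, S. Khot, Y. P. Liu and D. Minzer. Reasonable bounds for combinatorial lines of length three. arXiv:2411.15137.

\bibitem{Con} D. Conlon. Monochromatic combinatorial lines of length three. \emph{Proc. Amer. Math. Soc.}, 150, 2022.

\bibitem{DKT} P. Dodos, V. Kanellopoulos and K. Tyros. A simple proof of the density Hales-Jewett theorem. arXiv:1209.4986.

\bibitem{FK} H. Furstenberg and Y. Katznelson. A density version of the Hales-Jewett theorem. \emph{J. Anal. Math.}, 57:64--119, 1991.

\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney. Quasipolynomial bounds for the corners theorem. arXiv:2504.07006.

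\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka. Explicit separations between randomized and deterministic Number-on-Forehead communication. In \emph{Proceedings of STOC}, 2024.

\bibitem{KM} Z. Kelley and R. Meka. Strong bounds for 3-progressions. In \emph{Proceedings of FOCS}, 2023.

\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{LNR} M. Lewin, P. T. Nam and N. Rougerie. Derivation of Hartree's theory for generic mean-field Bose systems. \emph{Adv. Math.}, 254:570--621, 2014.

\bibitem{Mou} Y. Mouhib. Upper bounds, bracket ceilings, and the four-layer forcing hierarchy for Hales-Jewett numbers. arXiv:2612.00469.

\bibitem{Pol10} D. H. J. Polymath. Density Hales-Jewett and Moser numbers. arXiv:1002.0374.

\bibitem{Pol12} D. H. J. Polymath. A new proof of the density Hales-Jewett theorem. \emph{Ann. of Math. (2)}, 175:1283--1327, 2012.

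\bibitem{She} S. Shelah. Hales-Jewett numbers revisited. arXiv:2607.14732.

\bibitem{Shk} I. D. Shkredov. On a generalization of Szemer\'edi's theorem. \emph{Proc. London Math. Soc. (3)}, 93:723--760, 2006.

\end{thebibliography}

\end{document}
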